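\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wo}{w^{(o)}}
\newcommand{\wpp}{w^{(p)}}
\newcommand{\pr}{\mathsf p}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Non-uniqueness for compressible Navier--Stokes]{Sharp viscosity threshold and finite energy non-uniqueness for the compressible Navier--Stokes equations}
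\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the barotropic compressible Navier--Stokes equations on $\T^d$, $d\ge2$, with shear viscosity $(-\Delta)^\alpha$. Non-uniqueness of weak solutions with momentum in $L^2_{t,x}$ was known for $\alpha<1$, and for $\alpha=1$ when $d\ge3$. We prove that, for Lipschitz densities, the exact threshold is $\alpha=d/2$. Below it every smooth datum has infinitely many weak solutions. At and above it, weak-strong uniqueness holds without any energy inequality. For the classical viscosity and $d\ge3$ we also construct non-unique solutions with continuous kinetic energy, under every pressure law. Finally, for $P(\rho)=A\rho^\gamma$ and $1\le\gamma<\gamma_d$, where $\gamma_3=21/20$, we prove non-uniqueness in the Lions--Feireisl class of renormalized solutions satisfying the energy inequality.
\end{abstract}

\maketitle
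\tableofcontents

\section{Introduction and main results}

\subsection{Background}
We consider, on the torus $\T^d=\R^d/\Z^d$ with $d\geq2$, the compressible Navier--Stokes equations (CNS)
\begin{equation}\label{CNS}
\left\{\begin{aligned}
&\p_t\rho+\dv m=0,\\
&\p_tm+\cL(\rho^{-1}m)+\dv(\rho^{-1}m\otimes m)+\nabla P(\rho)=0,
\end{aligned}\right.
\qquad \cL:=\mu(-\Delta)^\alpha-(\mu+\nu)\nabla\dv .
\end{equation}
Here $\rho$ is the density, $m$ the momentum and $u=m/\rho$ the velocity. Throughout,
\[
\alpha>0,\qquad \mu>0,\qquad \nu+\tfrac2d\mu\ge0,\qquad P\in C^2(0,\infty).
\]
In particular $\mu+\nu\ge0$. The classical system is the case $\alpha=1$.

For $\alpha=1$ and $P(\rho)=A\rho^\gamma$, global finite energy weak solutions in three dimensions were obtained by Lions \cite{Lions} for $\gamma\ge9/5$, and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. Hong, Peng and Zhu \cite{HPZ} recently reached $\gamma>4/3$ on the torus; see also Liu and Zhang \cite{LZ}. Such solutions agree with a strong solution as long as the latter exists \cite{FJN}. Their uniqueness in general is a long-standing question.

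Convex integration, brought into fluid dynamics by De Lellis and Sz\'ekelyhidi \cite{DLS09,DLS10}, has settled several related questions for the incompressible equations. Buckmaster and Vicol \cite{BV} proved non-uniqueness in $C_tL^2_x$, and Cheskidov and Luo \cite{CL} in $L^p_tL^\infty_x$ for $p<2$. Both constructions use the pressure to absorb the trace of the error. This is not possible for \eqref{CNS}, where the pressure is determined by the density.

The first result for \eqref{CNS} is due to Li, Qu, Zeng and Zhang \cite{LQZZ}. For $d\ge2$ and $\alpha\in(0,1)$ they constructed infinitely many solutions with the same data, with $\rho\in C_tC^1_x$ and $m\in L^2_tC_x\cap L^p_tC^s_x$, where $\alpha+s<2\alpha/p$. Related results for systems with an additional field are in \cite{LQ,Oldroyd}. Huang and Zhou \cite{HZ} then treated $\alpha=1$ in dimensions $d\ge3$. Their solutions start from rest and satisfy $\rho\in C_tC^1_x$ and $m\in L^2_{t,x}\cap C_tH^{-1}_x\cap L^p_tC^s_x$ for $1+s<2/p$. In one dimension, Li, Qu and Zhang \cite{LQZ} proved uniqueness in $C_{t,x}\times C_tL^2_x$, and non-uniqueness for singular solutions whose flux is defined by frequency truncation.

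These works leave three questions. How far can $\alpha$ be increased, and what happens for $\alpha=1$, $d=2$? Can the kinetic energy be bounded in time? Can the energy inequality hold? We address all three.

\subsection{Main results}

\begin{definition}[Weak solutions]\label{def}
A pair $(\rho,m)$ is a \emph{weak solution} on $[0,T]$ if $\inf\rho>0$, the functions $\rho$, $P(\rho)$ and $|m|^2/\rho$ belong to $L^1_{t,x}$, the pair is continuous on $[0,T]$ with values in distributions, and \eqref{CNS} holds in distributions.

Let $\alpha=1$ and $P(\rho)=A\rho^\gamma$ with $A>0$. Put $H(\rho)=A\rho^\gamma/(\gamma-1)$ if $\gamma>1$, $H(\rho)=A\rho\log\rho$ if $\gamma=1$, and
\[
\cE=\int\tfrac12\rho|u|^2+H(\rho)\,dx,\qquad \mathcal D=\int\mu|\nabla u|^2+(\mu+\nu)|\dv u|^2\,dx .
\]
A weak solution is a \emph{Lions--Feireisl solution} if $\cE\in L^\infty_t$, $u\in L^2_tH^1_x$, and the following hold.
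\begin{itemize}
\item $\p_tb(\rho)+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0$ for every $b\in C^1(\R)$ that is constant for large arguments.
\item $\frac d{dt}\cE+\mathcal D\le0$ in distributions, and $\cE(t)+\int_0^t\mathcal D\le\cE(0)$ for a.e.\ $t$.
\end{itemize}
\end{definition}

A \emph{reference pair} is a smooth solution $(\wt\rho,\wt m)$ of the continuity equation such that $\wt\rho>0$ and $\int\wt m\,dx$ is constant in time. We write $\alpha_*=\max\{\alpha,1\}$ and consider exponents with
\begin{equation}\label{ps}
p\ge1,\qquad s\ge0,\qquad \frac{2\alpha_*}{p}>2\alpha_*-1+s .
\end{equation}

\begin{theorem}[Sharp viscosity threshold]\label{thmA}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] Let $\alpha<d/2$. For every reference pair there is a weak solution that agrees with it at $t=0$ and $t=T$ and satisfies
\[
\rho\in C^1_{t,x},\qquad m\in L^2_{t,x}\cap C_tH^{-\alpha_*}_x\cap L^p_tC^s_x\quad\text{for all $(p,s)$ as in \eqref{ps}}.
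\]
Given one such $(p,s)$ and $\ve>0$, one can require
$\|\rho-\wt\rho\|_{C^1_{t,x}}+\|m-\wt m\|_{C_tH_x^{-\alpha_*}\cap L^p_tC^s_x}\le\ve$.
Every smooth datum with $\rho_0>0$ has infinitely many such solutions.
\item[(ii)] Let $\alpha\ge d/2$, and let $(\bar\rho,\bar\rho U)$ be a weak solution with $\bar\rho\in C^1_{t,x}$ and $U\in C^2_{t,x}$. It is the only weak solution with its initial datum whose density is Lipschitz on $[0,T]\times\T^d$.
\end{enumerate}
In particular, a solution with Lipschitz density can leave the rest state $(1,0)$ if and only if $\alpha<d/2$.
\end{theorem}

\begin{theorem}[Non-uniqueness with continuous kinetic energy]\label{thmB}
Let $d\ge3$, $\alpha=1$ and $\ve>0$. For every reference pair that satisfies the momentum equation at $t=0$, there is a weak solution with the same initial datum such that
\[
\rho\in C_tC^1_x,\qquad m\in C_t(L^2_x\cap W^{1,1}_x),\qquad \|\rho-\wt\rho\|_{C_tC^1_x}+\|m-\wt m\|_{C_tW^{1,1}_x}\le\ve .
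\]
Every smooth datum with $\rho_0>0$ and $P(\rho_0)$ smooth has infinitely many such solutions.
\end{theorem}

\begin{theorem}[Non-uniqueness of Lions--Feireisl solutions]\label{thmC}
Let $d\ge3$, $\alpha=1$ and $P(\rho)=A\rho^\gamma$, where
\[
1\le\gamma<\gamma_d:=\frac{d-1}2+\frac{d-2}{4(d+2)},\qquad\text{so that }\gamma_3=\frac{21}{20}.
\]
For every reference pair there is a constant $E_0$ with the following property. For every $\ve>0$ there is an initial datum that has infinitely many Lions--Feireisl solutions on $[0,T]$, all satisfying
\[
\sqrt\rho\,u\in C_tL^2_x,\qquad \cE\le E_0,\qquad\rho\ge\wt\rho-\ve,\qquad
\|\rho-\wt\rho\|_{C_tL^\gamma_x}+\|u-\wt m/\wt\rho\|_{C_tH^1_x}\le\ve .
\]
\end{theorem}

\paragraph{\bf Comments on main results}\ \smallskip

$(i)$ {\bf The threshold.} Theorem \ref{thmA} decides every $\alpha>0$ and $d\ge2$ in the class of Lipschitz densities. The restrictions $\alpha<1$ for $d=2$ in \cite{LQZZ}, and $d\ge3$ for $\alpha=1$ in \cite{HZ}, cannot be removed in this class. This contrasts with the two-dimensional incompressible equations, for which uniqueness in $L^2_{t,x}$ fails \cite{CL}.

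For $\alpha\ge1$, \eqref{ps} is the whole supercritical side of the Lady\v zenskaja--Prodi--Serrin scaling for $L^p_tC^s_x$. For $\alpha=1$ it is the range of \cite{HZ}. For $\alpha<1$ it is larger than the range of \cite{LQZZ}, although we do not reprove their $L^2_tC_x$ bound.

$(ii)$ {\bf Finite energy.} Theorem \ref{thmB} is a compressible counterpart of the non-uniqueness theorem of \cite{BV}, valid for all pressure laws. To our knowledge, Theorem \ref{thmC} is the first non-uniqueness result in the Lions--Feireisl class, and it does not use vacuum. Letting $\ve\to0$ also shows that weak sequential stability fails for $\gamma<\gamma_d$. Indeed, a sequence of Lions--Feireisl solutions with bounded energy, and with densities converging in $C_tL^\gamma_x$, can converge to any reference pair. Thus the compactness on which \cite{Lions,FNP} rest does not extend to all $\gamma>1$ in three dimensions.

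$(iii)$ {\bf What remains open.} We do not claim that $\gamma_d$ is optimal. Theorem \ref{thmC} does not reach the exponents of \cite{FNP,HPZ}, for which uniqueness of Lions--Feireisl solutions remains open. In Theorem \ref{thmA}(ii) we use that $\p_t\rho$ is bounded, and we do not know whether $\rho\in C_tC^1_x$ suffices.

\subsection{Distinctions from earlier schemes}
As observed in \cite{LQZZ}, perturbations can only produce positive semidefinite stresses. Following \cite{HZ}, we measure an error by the integrated trace of a positive stress that balances it.

$(i)$ {\bf Shear flows.} Theorem \ref{thmA}(i) combines the temporal intermittency of \cite{CL}, the density corrector of \cite{LQZZ}, and the key idea of \cite{HZ}. That idea is to concentrate a shear flow transversally to its plane, so that its error has a small divergence-free majorant. We concentrate in all $d-2$ transversal directions.

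For Theorem \ref{thmB}, different cells of the torus are activated at different times, in a hierarchical order. The majorants are then no longer divergence free, and we balance them by temporal correctors.

$(ii)$ {\bf Mass concentrations.} A shear flow dissipates too much energy for Theorem \ref{thmC}. We use instead finitely many dense and rapidly oscillating balls of fluid, whose mass is much larger than their capacity. Moving concentrated densities were used for the transport equation in \cite{MS}. X.~Li \cite{XLi} used them for the inhomogeneous incompressible equations, obtaining solutions that are not renormalized and for which no energy inequality is imposed.

The new difficulty here is the pressure inside the balls. We confine it by a radial stress, and average the recoil by moving the balls along a long closed geodesic. Averaging along such trajectories is reminiscent of \cite{BCK}.

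$(iii)$ {\bf Rigidity.} Theorem \ref{thmA}(ii) rests on a space-time bilinear inequality for positive tensors. It is in the spirit of Serre's compensated integrability \cite{Serre} and of bilinear virial identities \cite{PV}.
\medskip

\paragraph{\bf Organization}
Section \ref{s2} states the main iteration. Its three cases are proved in Sections \ref{s3} and \ref{s4}. Section \ref{s5} contains the bilinear inequality, and Section \ref{s6} the proofs of the main results.
\medskip

\paragraph{\bf Notations}
We write $\|\cdot\|_q$ for the norm of $L^q(\T^d)$, and $(\dv E)_i=\sum_j\p_jE_{ij}$. Symmetric matrices are ordered as quadratic forms. For $f$ on $\R^d$ we put $f_\ell=\ell^{-d}f(\cdot/\ell)$, and compactly supported functions are periodized without comment. A \emph{rational direction} is a unit vector parallel to an element of $\Z^d$. For $\alpha=1$ we have $\cL v=-\dv\mathbb S(v)$, where $\mathbb S(v)=\mu(\nabla v+\nabla v^T)+\nu\dv v\,\Id$.

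\section{Main iteration and positive Reynolds stress}\label{s2}

Let $\cN(\rho,m)$ denote the left-hand side of the momentum equation in \eqref{CNS}. For a reference pair it is continuous and has zero spatial mean. We define the \emph{cost} of a vector field $f$ on $\T^d$ by
\[
[f]:=\inf\Big\{\int\tr R\,dx:\ R\in L^1,\ R=R^T\ge0,\ f+\dv R\text{ is constant}\Big\}.
\]
The cost is subadditive, positively homogeneous and translation invariant, and it ignores constants. It is not even in $f$. For symmetric tensors the definition gives
\begin{equation}\label{maj}
[\dv(E-B)]\le\int\tr(B-E)\,dx\quad\text{if }E\le B;\qquad\text{hence}\quad[\dv E]\le C\|E\|_\infty .
\end{equation}
If $f$ has zero mean, then
\begin{equation}\label{test}
\Big|\int f\cdot\varphi\,dx\Big|\le[f]\,\|\nabla\varphi\|_\infty .
\end{equation}

Fix a smooth nonincreasing function $\chi_0$ with $\chi_0=1$ on $[0,\frac12]$ and $\chi_0=0$ on $[1,\infty)$. Define a radial function $\phi\ge0$, supported in the closed unit ball, by $\nabla\phi=\chi_0'(|z|)z/|z|^d$.

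\begin{lemma}[Estimates of the cost]\label{cost}
There is a smooth compactly supported matrix kernel $\Gamma$ such that the following hold for $0<\ell\le1$.
\begin{enumerate}
\item[(i)] $[f]\le C\ell\,\|\phi_\ell*|f|\|_\infty+C\|\Gamma_\ell*f\|_\infty$. In particular, $[f]\le C\|f\|_1$.
\item[(ii)] If $\pr$ is supported in $\overline B_r(X)$, $r\le\ell/2$, and $|\pr|\le Fr^{1-d}$, then
\[
[\nabla\pr-F\ell\,\nabla\phi_\ell(\cdot-X)]\le CF\ell\qquad\text{and}\qquad[\nabla\pr]\le CF .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q(z)=\chi_0(|z|/\ell)\,z\otimes z/|z|^{d+1}$. Then $Q\ge0$ and $\int\tr Q\le C\ell$. For a smooth function $h$ of $\hat z=z/|z|$, homogeneity gives
\[
\dv(hQ)=\delta_0\int_{\mathbb S^{d-1}}h(\omega)\,\omega\,d\omega+h\,\ell\,\nabla\phi_\ell .
\]
(i) Put $c_d=d/|\mathbb S^{d-1}|$ and
\[
R(x)=c_d\int\big(|f(x-z)|-f(x-z)\cdot\hat z\big)Q(z)\,dz\ge0 .
\]
Then $\int\tr R\le C\ell\|f\|_1\le C\ell\|\phi_\ell*|f|\|_\infty$, and
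\[
f+\dv R=c_d\ell\,\nabla(\phi_\ell*|f|)+\Gamma_\ell*f,\qquad\Gamma:=-c_d\nabla\phi\otimes\hat z .
\]
The first term on the right is estimated by \eqref{maj}. So is the second, since a bounded field $g$ is, up to its mean, the divergence of $\nabla v+\nabla v^T-\dv v\,\Id$ with $v=\Delta^{-1}g$, and this tensor is bounded by $C\|g\|_\infty$. The last claim is the case $\ell=1$.

(ii) Take $X=0$ and $B=F(r^{1-d}\mathbf 1_{|z|<r}\Id+\mathbf 1_{|z|>r}Q)$. The field $B\hat z$ is continuous across $|z|=r$, so $\dv B=F\ell\nabla\phi_\ell$. Since $\pr\,\Id\le B$, \eqref{maj} gives the first bound. The second follows from the first with $\ell=1$.
\end{proof}

A tensor is called \emph{simple} if it is a finite sum $R=\sum_ia_i^2\,k_i\otimes k_i$, with smooth $a_i(t,x)$ and rational directions $k_i$.

\begin{lemma}[Decomposition]\label{dec}
Let $f$ be continuous on a compact time interval with values in $L^1$, and let $\ve>0$. There is a simple $R$ such that $[f+\dv R]\le\ve$ and $|\int\tr R\,dx-[f]|\le\ve$ at all times.
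\end{lemma}

\begin{proof}
By Lemma \ref{cost}(i) the cost is Lipschitz on $L^1$. At a fixed time, take an almost optimal tensor for $f$ and mollify it. Approximate the result uniformly by $\sum_j\chi_j^2(x)R_j$, where $\sum\chi_j^2=1$ and each $R_j$ is a constant nonnegative combination of matrices $k\otimes k$ with rational $k$. By \eqref{maj} this proves the claim near that time. Glue with a partition of unity $\sum\zeta_j^2(t)=1$.
\end{proof}

\begin{theorem}[Main iteration]\label{iter}
Let $(\rho,m)$ be a reference pair on an open interval $J$. Let $R$ be simple, with amplitudes compactly supported in $J\times\T^d$, and let $\ve>0$. In each case below there is a reference pair $(\rho',m')$, equal to $(\rho,m)$ outside a compact subset of $J$, such that the stated estimates hold with
\[
\cF:=\cN(\rho',m')-\cN(\rho,m)-\dv R .
\]
\begin{enumerate}
\item[(a)] If $\alpha<d/2$, then for any finitely many $(p,s)$ satisfying \eqref{ps},
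\[
\int_J[\cF]\,dt+\|\rho'-\rho\|_{C^1_{t,x}}+\|m'-m\|_{C_tH_x^{-\alpha_*}\cap L^p_tC^s_x}\le\ve,\qquad
\|m'-m\|^2_{L^2_{t,x}}\le\iint\rho\tr R+\ve .
\]
\item[(b)] If $\alpha=1$ and $d\ge3$, then at all times, with $C_0=C_0(d)$,
\[
[\cF]+\|\rho'-\rho\|_{C^1_x}+\|m'-m\|_{W^{1,1}_x}\le\ve,\qquad\|m'-m\|_2^2\le C_0\int\rho\tr R+\ve .
\]
\item[(c)] In the setting of Theorem \ref{thmC}, let $\max\{\gamma,\frac{d-1}2\}<\bar\gamma<\gamma_d$. Then $\rho'\ge\rho-\ve$ and, at all times,
\[
[\cF]+\|\rho'-\rho\|_{\bar\gamma}+\|u'-u\|_{H^1_x}+\Big|\int\rho'|u'|^2-\rho|u|^2-\tr R\,dx\Big|\le\ve .
\]
\end{enumerate}
\end{theorem}

It suffices to treat $R=a^2k\otimes k$, and then to add the summands one at a time. Indeed, the costs are subadditive. In (a) and (b), each momentum increment can be made arbitrarily small in a weak norm once the earlier smooth increments are fixed. It is then almost orthogonal to them, and the squared $L^2$ norms add.

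In all three cases we use a temporal corrector. Given a smooth symmetric tensor $Z$, put
\begin{equation}\label{corr}
z=\dv\dv Z,\qquad\wo=-\p_t\dv Z .
\end{equation}
Then $\p_tz+\dv\wo=0$, $\int\wo dx=0$ and $\p_t\wo=-\dv\p_t^2Z$.

\section{Perturbations by concentrated shear flows}\label{s3}

\subsection{Spatial building blocks}
Choose mutually orthogonal nonzero vectors $\xi_1,\dots,\xi_d\in\Z^d$ with $\xi_1\parallel k$. Put
\[
k'=\xi_2/|\xi_2|,\quad\Pi=k\otimes k+k'\otimes k',\quad\nabla_\Pi=\Pi\nabla,\quad\Delta_\Pi=\nabla_\Pi\cdot\nabla_\Pi,\quad\nabla^\perp=k\,(k'\cdot\nabla)-k'(k\cdot\nabla).
\]
A symmetric tensor is \emph{planar} if $E=\Pi E\Pi$. Let $\Psi$ be a function of $\xi_3\cdot x,\dots,\xi_d\cdot x$, let $b$ be an amplitude, and let $\Lambda=2\pi\lambda|\xi_2|$ with $\lambda\in\mathbb N$. Define
\begin{equation}\label{block}
S=-\sqrt2\,\Lambda^{-3}b\,\Psi\sin(\Lambda k'\cdot x),\qquad w=\nabla^\perp\Delta_\Pi S,\qquad D=\nabla_\Pi\nabla^\perp S+(\nabla_\Pi\nabla^\perp S)^T .
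\end{equation}
Then $D$ is planar, $w=\dv D$, $\Pi w=w$ and $\dv w=0$. No derivative in \eqref{block} falls on $\Psi$. The principal part of $w$ is
\[
\wpp=\sqrt2\,b\,\Psi\cos(\Lambda k'\cdot x)\,k,
\]
and every term of $w-\wpp$ has a derivative on $b$.

We shall set $(\rho_1,m_1)=(\rho+z,m+\wo)$, $u_1=m_1/\rho_1$ and $(\rho',m')=(\rho_1,m_1+w)$. Then
\begin{equation}\label{incr}
\cN(\rho',m')-\cN(\rho_1,m_1)=\dv\p_tD+\cL(\rho_1^{-1}w)+\dv\big(u_1\otimes w+w\otimes u_1+\rho_1^{-1}w\otimes w\big).
\end{equation}

\subsection{Proof of Theorem \ref{iter}(a)}
We first fix a large integer $\sigma$, and then let $\lambda\to\infty$ through multiples of $\sigma$. For a small $\kappa>0$ put
\[
\tau=\lambda^{2\alpha_*-\kappa},\qquad V=1\ \text{ if }\alpha<1,\qquad V=\lambda^{2-2\alpha-2\kappa}\ \text{ if }\alpha\ge1 .
\]
Since $\alpha<d/2$, we may assume $V\ge\lambda^{2-d}$. For $\kappa$ small and the given $(p,s)$, each of the quantities
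\begin{equation}\label{parA}
(\tau V)^{-\frac12},\qquad\lambda^{-1}(\tau V)^{\frac12},\qquad\lambda^{2\alpha-1}(V/\tau)^{\frac12},\qquad\lambda^{-\alpha_*}\tau^{\frac12},\qquad\lambda^s\tau^{\frac12-\frac1p}V^{-\frac12}
\end{equation}
tends to zero.
\medskip

\paragraph{\bf Momentum and density perturbations}
If $\alpha<1$, let $\Psi=1$. Otherwise $d\ge3$. Take $\psi_0\in C_c^\infty((0,1)^{d-2})$ with $\int\psi_0^2=1$, let $\psi$ be the periodization of $V^{-1/2}\psi_0(V^{-1/(d-2)}\,\cdot)$, and put $\Psi=\psi(\sigma\xi_3\cdot x,\dots,\sigma\xi_d\cdot x)$. The set $\Sigma=\supp\Psi$ has measure $\lesssim V$.

Take $g_0\in C_c^\infty(0,1)$ with $\int g_0^2=1$. Let $g_\tau$ be the $1$-periodic extension of $\tau^{1/2}g_0(\tau\,\cdot)$, and let $g(t)=g_\tau(\sigma t)$. Let $H$ be the periodic mean-free solution of $H''=g_\tau^2-1$. Both $H$ and $H'$ are bounded independently of $\tau$. Use \eqref{corr} and \eqref{block} with
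\[
Z=\sigma^{-2}H(\sigma t)\,a^2k\otimes k,\qquad b=g\sqrt{\rho_1}\,a .
\]
The functions $z,\p_tz,\wo$ are $O(\sigma^{-1})$ in every $C_tC^j_x$, uniformly in $\lambda$. Hence
\begin{equation}\label{A1}
\cN(\rho_1,m_1)-\cN(\rho,m)=-(g^2-1)\dv R+O(\sigma^{-1})\quad\text{in }L^\infty .
\end{equation}

Constants in $\lesssim$ may now depend on $\sigma$. On bounded intervals, $\|g\|_{L^p}\lesssim\tau^{1/2-1/p}$ and $\|g'\|_{L^1}\lesssim\tau^{1/2}$. Since $V^{-1/(d-2)}\le\lambda$ when $\alpha\ge1$,
\[
|\nabla^jw|+\lambda|\nabla^jD|+\lambda|\nabla^j(w-\wpp)|\lesssim|g|\lambda^jV^{-\frac12}\mathbf 1_\Sigma,\qquad
|\p_tD|\lesssim(|g|+|g'|)\lambda^{-1}V^{-\frac12}\mathbf 1_\Sigma .
\]
The functions $\Psi e^{\pm i\Lambda k'\cdot x}$ are bounded in $L^2$ and have no frequencies below $\Lambda$, so $\|w\|_{H^{-\alpha_*}}\lesssim|g|\lambda^{-\alpha_*}$. By \eqref{parA}, $w\to0$ in $C_tH_x^{-\alpha_*}\cap L^p_tC^s_x$.

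Moreover, $\rho_1^{-1}\wpp\otimes\wpp=g^2WR$, where $W=2\Psi^2\cos^2(\Lambda k'\cdot x)$. The function $W$ is nonnegative, $\sigma^{-1}$-periodic and constant along $k$, and it has mean one. Thus
\begin{equation}\label{avg}
\Big|\int(W-1)h\,dx\Big|\le C\sigma^{-1}\|h\|_{C^1},
\end{equation}
with $C$ independent of $\sigma$ and $\lambda$. The same holds for $g^2$ in time. This gives $\|\wpp\|_{L^2_{t,x}}^2=\iint\rho a^2+O(\sigma^{-1})$, and all the norm estimates in (a) follow.
\medskip

\paragraph{\bf Reynolds stress}
The tensor $\mathbf 1_\Sigma\Pi$ is divergence free. By \eqref{maj},
\begin{equation}\label{planar}
[\pm\dv E]\lesssim V\|E\|_\infty\quad\text{if $E$ is planar and supported in }\Sigma .
\end{equation}
We go through the terms of \eqref{incr}. By \eqref{planar},
\[
\int[\dv\p_tD]\,dt\lesssim\lambda^{-1}(\tau V)^{\frac12},\qquad
\int\big[\dv\big(\rho_1^{-1}(w\otimes w-\wpp\otimes\wpp)\big)\big]\,dt\lesssim\lambda^{-1}.
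\]
The terms containing $u_1$, and the bulk term $-(\mu+\nu)\nabla(w\cdot\nabla\rho_1^{-1})$, are divergences of symmetric tensors bounded by $C|g|V^{-1/2}$. Their integrated cost is $\lesssim(\tau V)^{-1/2}$.

For the shear viscosity write $\rho_1^{-1}w=\dv(\rho_1^{-1}D)-D\nabla\rho_1^{-1}$. By \eqref{planar} and Lemma \ref{cost}(i), for every integer $j\ge0$,
\[
[\pm(-\Delta)^j(\rho_1^{-1}w)]\lesssim|g|\lambda^{2j-1}V^{\frac12}.
\]
Fix $j>\alpha$. Splitting the symbol smoothly at frequency $\lambda$ gives $(-\Delta)^\alpha f=K_1*f+K_2*(-\Delta)^jf$, with $\|K_1\|_1\lesssim\lambda^{2\alpha}$ and $\|K_2\|_1\lesssim\lambda^{2\alpha-2j}$. Since $[K*f]\le\|K\|_1\max\{[f],[-f]\}$ for scalar $K$, we obtain
\[
\int[(-\Delta)^\alpha(\rho_1^{-1}w)]\,dt\lesssim\lambda^{2\alpha-1}(V/\tau)^{\frac12}.
\]

By \eqref{A1}, the only term of $\cF$ that remains is the oscillation error $g^2(W-1)\dv R$. By \eqref{avg} and Lemma \ref{cost}(i), its cost is at most $g^2(C\ell+C_\ell\sigma^{-1})$, uniformly in $\lambda$. Choose $\ell$ small, then $\sigma$ large, and finally $\lambda$ large. In view of \eqref{parA}, this proves (a). \qed

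\subsection{Space-time building blocks}
For a large integer $K$ set
\[
h=K^{40d},\qquad\ell=K^{-41},\qquad\theta=2^{-40}K^{-7}h^{-1}.
\]

\begin{lemma}[Hierarchical concentration]\label{hier}
Let $d\ge3$. There are smooth functions $\Omega_i,Z_i$ on $\R\times\T^d$, $i=0,1,2$, with the following properties, where $\Theta_i=\Omega_i^2$. The constants do not depend on $K$.
\begin{enumerate}
\item[(i)] $|\p_t^l\nabla^j\Omega_i|\lesssim h^{1/2}\theta^{-l}\ell^{-j}$, and $\Theta_{i+1}\gtrsim h$ on $\supp\Theta_i$ for $i=0,1$.
\item[(ii)] At each time, $\supp\Theta_i$ lies in a $K^{-1}$-periodic union of cubes of side $\ell$, of total measure $\lesssim h^{-1}$.
\item[(iii)] $\p_t^2Z_i=\Theta_i-1$. At each time, $\|Z_i\|_{C^{3+j}}\lesssim K^{-1}\ell^{-j}$ and $\|\p_tZ_i\|_{C^j}\lesssim\ell^{-j}$ for all $j\ge0$, and
\[
\|Z_i\|_{W^{4,3}}+\sum_{j=1}^3\|\p_tZ_i\|_{W^{j,3/j}}\lesssim K^{-1}.
\]
\end{enumerate}
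\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\R^d)$ with $\sum_{l\in\Z^d}\chi^2(\cdot-l)=1$. Take $g\in C_c^\infty(0,1)$, symmetric about $\frac12$, with $\int g^2=1$. The three profiles come from three choices of $(\chi,g)$, each positive on the supports of the preceding one. We drop the index $i$.

For $l\in\{0,\dots,K-1\}^d$ let $\omega_l$ be the periodization of $K^{d/2}\chi(Kx-l)$. For large $K$, the average of $\omega_l^2$ over $l$ equals one.

Divide $\R$ into time slots of generation $0$, of length $K^{-7}$. For $1\le n\le40$, divide each slot of generation $n-1$ into $2K^d$ equal slots of generation $n$. Label them by listing all indices $l$ in some order, and then in the reverse order. Put $\Omega^{(0)}=1$, and
\[
\Omega^{(n)}=\Omega^{(n-1)}\,\omega_l(K^nx)\quad\text{on a slot of generation $n$ with label }l .
\]
On a slot $[t_*,t_*+\theta)$ of generation $40$, put $\Omega=\Omega^{(41)}=g((t-t_*)/\theta)\,\Omega^{(40)}$. This function is smooth and (i) holds. By induction, for $n\le40$ the support of $\Omega^{(n)}(t)$ is covered by grid cubes of side $K^{-n-1}$ of total measure at most $(CK^{-d})^n$. This gives (ii).

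For $1\le n\le41$ let $f_n=(\Omega^{(n)})^2-(\Omega^{(n-1)})^2$. On each slot of generation $n-1$, the function $f_n(\cdot,x)$ has zero mean and is even about the midpoint. It therefore has a second primitive $Z^{(n)}$ in time that vanishes, together with $\p_tZ^{(n)}$, at both ends of each slot.

At each point only boundedly many $\omega_l$ are nonzero. Hence $\int_{\rm slot}|\nabla^jf_n|\,dt\lesssim K^{-7}\ell_n^{-j}$, where $\ell_n=\max\{K^{-n-1},\ell\}$. It follows that
\[
|\nabla^j\p_tZ^{(n)}|\lesssim K^{-7}\ell_n^{-j},\qquad|\nabla^jZ^{(n)}|\lesssim K^{-14-d(n-1)}\ell_n^{-j}.
\]
At each time these functions are supported in a set of measure $\lesssim K^{-d(n-1)}$. Since $\ell_n^{-1}\le K^2K^{n-1}$ and $d\ge3$, the function $Z=\sum_nZ^{(n)}$ satisfies (iii). It is smooth because $\p_t^2Z=\Theta-1$.
\end{proof}

We also use a standard form of integration by parts. Let $F$ be smooth, $1$-periodic and mean-free. Let $\xi\in\Z^d$, and let $v$ be a vector field with $|\nabla^jv|\lesssim BL^j$, where $L\le|\xi|$. Then for every $n\ge1$,
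\begin{equation}\label{anti}
F(\xi\cdot x)\,v=\dv E+f,\qquad|E|\lesssim\frac{B\|F\|_{L^1}}{|\xi|}\mathbf 1_{\supp v},\qquad|f|\lesssim B\|F\|_{L^1}\Big(\frac L{|\xi|}\Big)^n,
\end{equation}
with $E$ symmetric. To see this, let $F_1$ be the mean-free primitive of $F$, so that $\|F_1\|_\infty\le\|F\|_{L^1}$. Put
\[
\Upsilon=|\xi|^{-2}\big(v\otimes\xi+\xi\otimes v-|\xi|^{-2}(v\cdot\xi)\,\xi\otimes\xi\big).
\]
Then $F(\xi\cdot x)v=\dv(F_1(\xi\cdot x)\Upsilon)-F_1(\xi\cdot x)\dv\Upsilon$, and we iterate on the last term.

\subsection{Proof of Theorem \ref{iter}(b)}
Let $K\to\infty$, and set
\[
\sigma=K^{42},\qquad V=K^{-9},\qquad\eta=K^{-1/2},\qquad\lambda=\lceil\theta^{-1/2}\rceil\sim K^{7/2}h^{1/2}.
\]
Since $d\ge3$, we have $h^{1/2}\ge K^{60}$ and $\lambda\ge K^{63}$. All estimates below are uniform in time.
\medskip

\paragraph{\bf Momentum and density perturbations}
Take $\psi_0,\psi_1\in C_c^\infty(0,1)$ of unit $L^2$ norm, with $\psi_1>0$ on $\supp\psi_0$. Let $\Psi$ and $\Psi_1$ be the periodizations of $V^{-1/2}\psi_0(\cdot/V)$ and $V^{-1/2}\psi_1(\cdot/V)$, evaluated at $\sigma\xi_3\cdot x$. Their squares have average one on every grid cube of side $\ell$. Take $0\le\zeta\in C_c^\infty(J)$ with $\zeta=1$ on the time support of $a$. Use \eqref{corr} and \eqref{block} with
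\[
Z=Z_0R+\eta\zeta\,(Z_1\Pi+Z_2\Id),\qquad b=\sqrt{\rho_1}\,a\,\Omega_0 .
\]
By Lemma \ref{hier}(iii), $z\to0$ in $C^1\cap W^{2,3}$ and $\wo\to0$ in $L^3\cap W^{1,3/2}\cap W^{2,1}$. By H\"older's inequality, $\cN(\rho_1,m_1)-\cN(\rho,m)-\p_t\wo\to0$ in $L^1$. Therefore
\begin{equation}\label{B1}
\cN(\rho_1,m_1)-\cN(\rho,m)-\dv R=-\dv\big(\Theta_0R+\eta\zeta\Theta_1\Pi+\eta\zeta\Theta_2\Id\big)+o(1)\quad\text{in }L^1 .
\end{equation}

The same lemma gives $|u_1|\lesssim\ell^{-1}$ and $|\p_t^l\nabla^jb|\lesssim h^{1/2}\theta^{-l}\ell^{-j}$ for $l\le1$. Thus
\begin{equation}\label{B2}
\begin{gathered}
|w|\lesssim(h/V)^{\frac12}\le K^{-55}h,\qquad|w-\wpp|\lesssim K^{-22}(h/V)^{\frac12},\\
|(\Id-\Pi)\nabla w_i|\lesssim\sigma V^{-1}(h/V)^{\frac12}\le K^{-4}h,\qquad
|\p_tD|+|\nabla_\Pi w|\lesssim\lambda(h/V)^{\frac12}\lesssim K^{-1}h/V .
\end{gathered}
\end{equation}
These fields are supported in $\supp\Theta_0\cap\supp\Psi$, a set of measure $\lesssim V/h$. So $\|w\|_{W^{1,1}}\lesssim K^{-1}$ and $\|w-\wpp\|_2\to0$. By Lemma \ref{hier}(i) and (ii),
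\[
\|\wpp\|_2^2\le2\int\rho_1a^2\Theta_0\Psi^2\,dx\le C_0\int\rho a^2dx+o(1).
\]
This proves the norm estimates in (b).
\medskip

\paragraph{\bf Reynolds stress}
We claim that
\begin{equation}\label{B3}
\cF=\dv(E_1-\eta\zeta\Theta_1\Psi_1^2\Pi)+\dv(E_2-\eta\zeta\Theta_2\Id)+o(1)\quad\text{in }L^1,
\end{equation}
where $E_1$ is planar, $E_2$ is symmetric, and
\[
|E_1|\lesssim K^{-1}\zeta\Theta_1\Psi_1^2,\qquad|E_2|\lesssim K^{-1}\zeta\Theta_2 .
\]
Take $E_1=\p_tD-\mu\rho_1^{-1}(\nabla_\Pi w+\nabla_\Pi w^T)$. It satisfies the bound by \eqref{B2}. The rest of $\mathbb S(\rho_1^{-1}w)$, the terms with $u_1$ in \eqref{incr}, and $\rho_1^{-1}(w\otimes w-\wpp\otimes\wpp)$ are $O(K^{-1}h)$ and supported in $\supp\Theta_0$. They go into $E_2$.

Comparing \eqref{incr} and \eqref{B1} with \eqref{B3}, we are left with
\[
(\Psi^2-1)\dv(\Theta_0R)+\cos(2\Lambda k'\cdot x)\,\Psi^2\dv(\Theta_0R)+\eta\zeta\,(\Psi_1^2-1)\,\Pi\nabla\Theta_1 .
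\]
Apply \eqref{anti} to the first and third terms with $B=h/\ell$, $L=K^{41}$ and $|\xi|\sim K^{42}$, keeping the factor $\eta\zeta$ outside. Apply it to the second term with $B=K^{50}h$, $L=K^{51}$ and $|\xi|\gtrsim K^{63}$. The resulting tensors are $O(K^{-1}\zeta h)$ and supported in $\supp\Theta_1$, so they also go into $E_2$. The remainders tend to zero if $n$ is large. This proves \eqref{B3}.

Since $K^{-1}\ll\eta$, \eqref{maj} now gives $[\cF]\lesssim\eta\int(\Theta_1\Psi_1^2+\Theta_2)\,dx+o(1)\to0$. \qed

\section{Perturbations by mass concentrations}\label{s4}

We prove Theorem \ref{iter}(c). We choose first a small $\beta>0$, then a large integer $\sigma$, and then let the integer $K$ tend to infinity. The symbols $\lesssim$, $O(\cdot)$ and $o(1)$ refer to this last limit and are uniform in time. Constants $C$ may depend on $a$, but not on $\beta$, $\sigma$ or $K$.

\subsection{Building blocks}
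For a small fixed $\kappa>0$, set
\[
N=4\sigma^d,\quad\omega=2\pi K^{d+2},\quad M=\frac2{N\beta^2\omega^2},\quad r_1=K^{-\frac{2d+3}{d-2}},\quad r_2=K^{-\frac{2d+4+\kappa}{d-2}}.
\]
The function $F(r)=M^{\bar\gamma}r^{d-1-d\bar\gamma}$ measures the pressure force in a ball of mass $M$ and radius $r$. It is decreasing, and
\begin{equation}\label{force}
F(r_2)\lesssim K^{1-\kappa},\qquad F(r_1)\lesssim K^{-\kappa}.
\end{equation}
Indeed, $F(r_2)\sim K^{\kappa\bar\gamma}r_2^{-(2\bar\gamma-d+1)}$, and $\bar\gamma<\gamma_d$ means precisely that $2\bar\gamma-d+1<\frac{d-2}{2d+4}$. This gives the first bound for small $\kappa$. The second follows because $r_1/r_2\ge K^{1/(d-2)}$ and $d\bar\gamma-d+1\ge\frac12(d-1)(d-2)\ge d-2$.

Choose points $y_1,\dots,y_N$ with phases $\vartheta_j\in\{0,\frac\pi2,\pi,\frac{3\pi}2\}$, so that each grid cube of side $1/\sigma$ contains one point of each phase. We may require the closed geodesics $y_j+\R k$ to be distinct. Fix $r_0<\frac14$ smaller than half their mutual distances.

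Take intervals $J\Supset J_1\Supset\dots\Supset J_5$, with the time support of $a$ inside $J_5$. For $i\le4$ take $\zeta_i\in C_c^\infty(J_i;[0,1])$ with $\zeta_i=1$ on $J_{i+1}$. Let $\varsigma'=\zeta_2$, with $\varsigma(t)=t$ on $J_3$. Define
\begin{gather*}
r(t)=r_0\,(r_1/r_0)^{\zeta_1(t)}(r_2/r_1)^{\zeta_4(t)},\qquad\xi=(1,K,\dots,K^{d-1}),\qquad Y_j(t)=y_j+K^2\varsigma(t)\,\xi,\\
\Phi(t,\vartheta,y)=y+\beta\,a(t,y)\sin\vartheta\;k,\qquad X_j(t)=\Phi(t,\omega t+\vartheta_j,Y_j(t)).
\end{gather*}
For small $\beta$, the maps $\Phi(t,\vartheta,\cdot)$ are diffeomorphisms within $C\beta$ of the identity in $C^1$. The balls $\overline B_r(X_j)$ are disjoint. We have $|\dot r|\lesssim r\log K$ and $|\ddot r|\lesssim r\log^2K$, and
\begin{equation}\label{traj}
\begin{aligned}
\dot X_j&=\beta\omega\,a(t,Y_j)\cos(\omega t+\vartheta_j)\,k+O(K^{d+1}),\\
\ddot X_j&=-\beta\omega^2a(t,Y_j)\sin(\omega t+\vartheta_j)\,k+O(K^{2d+3}).
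\end{aligned}
\end{equation}
Thus the balls first contract, then start to drift, then contract further, and finally oscillate. More precisely:
\begin{itemize}
\item outside $J_2$ we have $\dot X_j=0$;
\item on $J_2\setminus J_5$ we have $r\le r_1$ and $|\dot X_j|\lesssim K^{d+1}$;
\item on $J_5$ we have $r=r_2$ and $|\dot X_j|\lesssim K^{d+2}$.
\end{itemize}
Consequently,
\begin{equation}\label{cap}
(1+|\dot X_j|^2)\min\{r^{d-2},M^{1-2/d}\}\lesssim K^{-\kappa}.
\end{equation}

Let $\varphi=c\exp(-1/(1-|x|^2))\mathbf 1_{|x|<1}$, normalized by $\int\varphi=1$. The building blocks are
\[
z_j=M\varphi_r(x-X_j),\qquad v_j=\dot X_j+\frac{\dot r}r(x-X_j)\quad\text{on }B_r(X_j).
\]
They satisfy
\begin{equation}\label{ball}
\p_tz_j+\dv(z_jv_j)=0,\qquad\p_t(z_jv_j)+\dv(z_jv_j\otimes v_j)=z_j\Big(\ddot X_j+\frac{\ddot r}r(x-X_j)\Big).
\end{equation}

\subsection{Momentum and density perturbations}\ \smallskip

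\paragraph{\bf Temporal corrector}
Put $\ell=1/K$ and $\eta=K^{-\kappa/2}$. The recoil from confining the balls is described by
\[
\pr(t,s,x)=\eta\,\zeta_3(t)\sum_j\phi_\ell\big(x-\Phi(t,2\pi K^ds+\vartheta_j,\,y_j+s\xi)\big).
\]
This function is $1$-periodic in $s$, and $\pr^*(t,x):=\pr(t,K^2t,x)=\eta\zeta_3\sum_j\phi_\ell(x-X_j)$. We claim that
\begin{equation}\label{occ}
\int_0^1|\p_t^i\nabla^n\pr|\,ds\lesssim\eta K^{i+n}.
\end{equation}
Write $s=(l+s')K^{-d}$, with $0\le l<K^d$ an integer and $s'\in[0,1)$. For fixed $s'$ the angle in $\Phi$ is fixed modulo $2\pi$. The points $lK^{-d}\xi$ are $K^{-1}$-separated in $\T^d$: if $K^i$ is the largest power of $K$ dividing $l\neq0$, then the coordinate $l/K^{i+1}$ is at least $1/K$ from $\Z$. So at a given $x$ only boundedly many $l$ contribute, each by $O(\eta K^{d+i+n})$. This proves \eqref{occ}.

Let $H(t,s,x)$ be the periodic mean-free solution of $\p_s^2H=\pr-\int_0^1\pr\,ds$. Both $H$ and $\p_sH$ satisfy the bounds in \eqref{occ} pointwise. Use \eqref{corr} with $Z=K^{-4}H(t,K^2t,x)\,\Id$. Then
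\begin{equation}\label{C1}
|\nabla^nz|\lesssim\eta K^{n-2},\qquad|\nabla^n\wo|\lesssim\eta K^{n-1},\qquad\p_t^2Z=(\pr^*+O(\eta))\,\Id .
\end{equation}

\paragraph{\bf The new pair}
We take the mass of the balls from the surrounding fluid, and restore the total momentum by a constant:
\begin{align*}
\rho_1&=\rho+z-M\sum_j\varphi_{r_0}(x-Y_j),&\rho'&=\rho_1+\sum_jz_j,\\
m_1&=m+\wo-M\sum_j\dot Y_j\,\varphi_{r_0}(x-Y_j)-M\sum_j(\dot X_j-\dot Y_j),&m'&=m_1+\sum_jz_jv_j .
\end{align*}
The pair $(\rho',m')$ solves the continuity equation, has constant total momentum, and equals $(\rho,m)$ outside $J_1$.

Put $u_1=m_1/\rho_1$. By \eqref{C1}, $\rho_1-\rho\to0$ in $C^2_x$, $u_1-u\to0$ in $C^1_x$, and $|\nabla^2u_1|\lesssim K$. In particular $\rho'\ge\rho_1\ge\rho-o(1)$. Also $\|z_j\|_{\bar\gamma}^{\bar\gamma}\lesssim r_2F(r_2)\to0$, so $\rho'\to\rho$ in $L^{\bar\gamma}$.

Let $c_j=z_j/(\rho_1+z_j)$ be the mass fraction of the $j$-th ball. Since the balls are disjoint,
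\begin{equation}\label{mix}
\begin{gathered}
u'=u_1+\sum_jc_j(v_j-u_1),\qquad\rho'u'\otimes u'=\rho_1u_1\otimes u_1+\sum_j(z_jv_j\otimes v_j-E_j),\\
E_j:=\rho_1c_j\,(v_j-u_1)\otimes(v_j-u_1).
\end{gathered}
\end{equation}
For every $\delta>0$ and $n\le2$ we have $|\nabla^n\varphi|\le C_\delta\varphi^{1-\delta}$. As $Mr^{-d}$ is at most a fixed power of $K$ and $\rho_1$ is bounded below, this gives $|\nabla^nc_j|\lesssim K^{C\delta}r^{-n}c_j^{1-\delta}$. Moreover $\int c_j\lesssim\min\{r^d,M\}$. Taking $\delta$ small and using H\"older's inequality, we get
\[
\int c_j+|\nabla c_j|+|\nabla c_j|^2+|\nabla^2c_j|\,dx\lesssim K^{\kappa/2}\min\{r^{d-2},M^{1-2/d}\}.
\]
On the $j$-th ball,
\[
|v_j-u_1|\lesssim|\dot X_j|+\log K,\qquad|\nabla(v_j-u_1)|\lesssim\log K,\qquad|\nabla^2(v_j-u_1)|\lesssim K .
\]
Using \eqref{cap} and $KM\to0$, we conclude that
\begin{equation}\label{C2}
\|u'-u_1\|_{H^1}+\|u'-u_1\|_{W^{2,1}}+\sum_j\|E_j\|_{W^{1,1}}\to0 .
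\end{equation}
Finally, take the trace in \eqref{mix} and use \eqref{traj}. The sum of $\cos^2$ over the four phases equals $2$, so
\[
\int\rho'|u'|^2-\rho|u|^2\,dx=\frac2N\sum_ja^2(t,Y_j)\cos^2(\omega t+\vartheta_j)+o(1)=\int a^2dx+\mathrm{err},\qquad|\mathrm{err}|\le\frac C\sigma+o(1).
\]
It remains to estimate $[\cF]$.

\subsection{Reynolds stress}
The time derivative of $M\dot Y_j\varphi_{r_0}(x-Y_j)$ is $O(K^{-2})$, and spatial constants have no cost. Hence \eqref{C1} and \eqref{maj} show that $\cN(\rho_1,m_1)-\cN(\rho,m)+\nabla\pr^*$ has cost $o(1)$. By \eqref{ball}, \eqref{mix}, \eqref{C2} and Lemma \ref{cost}(i),
\[
[\cF]\le\Big[\sum_j\nabla\pr_j-\nabla\pr^*\Big]+[G-\dv R]+o(1),
\]
where $\pr_j=P(\rho_1+z_j)-P(\rho_1)$ and, by \eqref{traj},
\[
G=-\frac2{N\beta}\sum_ja(t,Y_j)\sin(\omega t+\vartheta_j)\,\varphi_{r_2}(x-X_j)\,k .
\]

\paragraph{\bf Pressure error}
The function $\pr_j$ is supported in $\overline B_r(X_j)$, and $|\pr_j|\lesssim Mr^{-d}+(Mr^{-d})^{\bar\gamma}$. Distinguishing the cases $Mr^{-d}\ge1$ and $Mr^{-d}<1$, we get
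\[
r^{d-1}\|\pr_j\|_\infty\lesssim F(r)+M^{1-1/d}.
\]
On $J_3$ we have $r\le r_1\le\ell/2$. By \eqref{force}, the right-hand side is at most $\eta/\ell$ for large $K$, including its implicit constant. Lemma \ref{cost}(ii) gives
\[
[\zeta_3\nabla\pr_j-\eta\zeta_3\nabla\phi_\ell(\cdot-X_j)]\le C\eta .
\]
Where $\zeta_3\ne1$ we have $r\ge r_1$. There the same lemma and \eqref{force} give $[(1-\zeta_3)\nabla\pr_j]\lesssim K^{-\kappa}$. Summing over $j$, the pressure error has cost $o(1)$.
\medskip

\paragraph{\bf Oscillation error}
Let $\vartheta$ run over the four angles $\omega t+\vartheta_j$. Define $G_\beta$ by
\[
\int G_\beta\cdot f\,dx=-\frac1{2\beta}\sum_\vartheta\int a(t,y)\sin\vartheta\;k\cdot f(\Phi(t,\vartheta,y))\,dy .
\]
Then $|G_\beta|\le C/\beta$, and $\int G\cdot f$ is a Riemann sum for this expression. Thus
\[
\Big|\int(G-G_\beta)\cdot f\Big|\le C_\beta\|f\|_{C^1}(\sigma^{-1}+r_2),\qquad
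\int|G|\,f\le\frac C\beta\int f+C_\beta\|f\|_{C^1}(\sigma^{-1}+r_2),
\]
the second for scalar $f\ge0$. Lemma \ref{cost}(i), at the scale $\beta^2$, gives $[G-G_\beta]\le C\beta+C_\beta\sigma^{-1}+o(1)$.

Since $\sum_\vartheta\sin\vartheta=0$, we may subtract $f(y)$ from $f(\Phi)$ in the definition of $G_\beta$. This shows that $G_\beta=\dv(A_\beta\,k\otimes k)$, where
\[
\int A_\beta f\,dx=\frac12\sum_\vartheta\sin^2\vartheta\int_0^1\!\!\int a^2(t,y)\,f\big(y+s\beta a(t,y)\sin\vartheta\,k\big)\,dy\,ds .
\]
A change of variables and $\sum_\vartheta\sin^2\vartheta=2$ give $|A_\beta-a^2|\le C\beta$. By \eqref{maj}, $[G_\beta-\dv R]\le C\beta$.

Altogether $[\cF]\le C\beta+C_\beta\sigma^{-1}+o(1)$. This completes the proof of Theorem \ref{iter}. \qed

\section{Rigidity of positive stresses}\label{s5}

Let $G_s$ now denote the heat kernel. On $\R\times\T^d$ define
\[
\cK(t,x)=\int_0^1\mathbf 1_{|t|<\theta}\,G_{\theta^{1/\alpha}}(x)\,d\theta .
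\]

\begin{lemma}[Bilinear inequality]\label{bil}
Let $d\ge2$ and $\alpha\ge d/2$. Let $R\in L^1(\R\times\T^d)$ be symmetric and nonnegative, and put $X=\iint\tr R$. Then, with convolution and Fourier transform taken in space-time,
\[
\sum_{\xi\in2\pi\Z^d\setminus\{0\}}\int_\R\frac{|\widehat R(\tau,\xi)\xi|^2}{\tau^2+|\xi|^{4\alpha}}\,d\tau\le CX^2+CX\,\|\cK*\dv\dv R\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
By spatial mollification and Fatou's lemma, we may assume that $R\in L^1_tC^j_x$ for all $j$.

Let $\mathsf H=-\nabla^2\cK(t,z)$, with $0<|t|<1$. We first show that the trace of $\mathsf H$ on any two-dimensional plane is at least $-C$. On $\R^d$, such a trace of $-\nabla^2G_s$ is at least $G_s\,(s^{-1}-|z|^2/4s^2)$. With $f(s)=s^{-1}e^{-|z|^2/4s}$, we have
\[
s^{\alpha-1}G_s\Big(\frac1s-\frac{|z|^2}{4s^2}\Big)=-(4\pi)^{-d/2}s^{\alpha-d/2}f'(s).
\]
Since $\alpha\ge d/2$, integration by parts gives $-\int_{s_0}^1s^{\alpha-d/2}f'\,ds\ge-f(1)=-e^{-|z|^2/4}$ for every $s_0\in(0,1)$. As $\cK=\alpha\int_{|t|^{1/\alpha}}^1s^{\alpha-1}G_s\,ds$, summing over the lattice proves the claim.

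For $R_1=v\otimes v$ and $R_2=v'\otimes v'$, the expression
\[
(\mathsf H:R_1)\tr R_2+(\mathsf H:R_2)\tr R_1-2\tr(R_1\mathsf HR_2)
\]
equals $|v\wedge v'|^2$ times the trace of $\mathsf H$ on a plane containing $v$ and $v'$. By bilinearity, it is at least $-C\tr R_1\tr R_2$ for all $R_1,R_2\ge0$. Take $R_1=R(t,x)$, $R_2=R(t',x')$ and $\mathsf H=\mathsf H(t-t',x-x')$, and integrate in all variables. We obtain
\begin{equation}\label{pos}
\langle\dv R,\cK*\dv R\rangle\le CX^2-\langle\tr R,\cK*\dv\dv R\rangle .
\end{equation}

The spatial Fourier coefficient of $\cK$ is $\int(\theta-|t|)_+\,d\varpi(\theta)$. Here $\varpi\ge0$ is minus the derivative on $(0,\infty)$ of $\mathbf 1_{\theta<1}\exp(-\theta^{1/\alpha}|\xi|^2)$. Its density is $\gtrsim|\xi|^{2\alpha}$ for $\theta|\xi|^{2\alpha}\in[\frac12,1]$. Therefore
\[
\widehat\cK(\tau,\xi)=\int\frac{4\sin^2(\theta\tau/2)}{\tau^2}\,d\varpi(\theta)\gtrsim\frac1{\tau^2+|\xi|^{4\alpha}},
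\]
and \eqref{pos} gives the result.
\end{proof}

\section{Proof of main results}\label{s6}

A reference pair on $[0,T]$ extends to a slightly larger open interval $I$: extend $m$ with constant mean and integrate the continuity equation. We write $\cN_q=\cN(\rho_q,m_q)$. If Theorem \ref{iter} is applied to $\chi^2(t)R$ with $0\le\chi\le1$, then
\begin{equation}\label{step}
[\cN(\rho',m')]\le(1-\chi^2)[\cN(\rho,m)]+\chi^2[\cN(\rho,m)+\dv R]+[\cF].
\end{equation}

\paragraph{\bf Proof of Theorem \ref{thmA}(i)}
Choose a sequence of pairs $(p_j,s_j)$ satisfying \eqref{ps}, starting with the prescribed one, such that every pair in \eqref{ps} has $p\le p_j$ and $s\le s_j$ for some $j$. Start the iteration from $(\wt\rho,\wt m)$.

At step $q$, take $R$ from Lemma \ref{dec} for $\cN_q$. Take $\chi\in C_c^\infty(0,T)$ such that $\int(1-\chi^2)[\cN_q]\,dt$ is small, and apply Theorem \ref{iter}(a) to $\chi^2R$. By \eqref{step} we can arrange that
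\[
\int_0^T[\cN_{q+1}]\,dt\le4^{-q},\qquad\|m_{q+1}-m_q\|^2_{L^2_{t,x}}\le\sup\rho_q\int_0^T[\cN_q]\,dt+4^{-q}.
\]
We also make the increments in $C^1_{t,x}$, in $C_tH_x^{-\alpha_*}$ and in $L^{p_j}_tC^{s_j}_x$, for $j\le q+1$, at most $2^{-q-1}\ve$. We may assume $\ve<\frac12\min\wt\rho$.

The sequence converges in all these spaces, and $m_q$ converges in $L^2_{t,x}$. Hence the nonlinear terms converge in $L^1$. By \eqref{test} the limit is a weak solution. The values at $t=0$ and $t=T$ are never changed.

Given a smooth datum, let $\bar m_0=\int m_0$. Take a smooth mean-free field $\mathsf m$ and a cutoff $\chi$ equal to one near $t=0$, and put
\begin{equation}\label{ref}
\wt m=\bar m_0+\chi(t)(m_0-\bar m_0+t\,\mathsf m)+jt^2\mathsf v,\qquad\wt\rho=\rho_0-\int_0^t\dv\wt m\,dt' .
\end{equation}
Here $\mathsf v\ne0$ is smooth, mean-free and divergence free, and $j\in\mathbb N$. If $\chi$ has small support, these are reference pairs. Approximating them closely enough gives infinitely many distinct solutions. \qed
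\medskip

\paragraph{\bf Proof of Theorem \ref{thmB}}
We iterate in the same way with Theorem \ref{iter}(b), keeping $\cN_q(0)=0$. Choose $t_q>0$ so that $[\cN_q]\le4^{-q-1}$ on $[0,t_q]$. Take $\chi$ compactly supported in $I\cap(0,\infty)$ and equal to one on $[t_q,T]$. Then we can arrange that, on $[0,T]$,
\[
[\cN_{q+1}]\le4^{-q},\qquad\|m_{q+1}-m_q\|_2^2\le C_0\sup\rho_q\,[\cN_q]+4^{-q},
\]
with increments at most $2^{-q-1}\ve$ in $C_tC^1_x\times C_tW^{1,1}_x$. The limit is the required solution. For the last statement use \eqref{ref} with $\mathsf m=-\cL(m_0/\rho_0)-\dv(m_0\otimes m_0/\rho_0)-\nabla P(\rho_0)$. \qed
\medskip

\paragraph{\bf Proof of Theorem \ref{thmC}}
Shrink $I$ so that the reference pair is smooth on its closure. Choose an affine function $e$ such that, on $I$,
\[
e'\le-1-\mathcal D(\wt m/\wt\rho),\qquad2(e-\cE(\wt\rho,\wt m))>[\cN(\wt\rho,\wt m)].
\]
Put $E_0=e(0)$. The \emph{gap} of a pair is $\Delta=2(e-\cE)$. We call the pair \emph{strict} at the times where $\Delta>[\cN]$.

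\emph{The basic step.} Let a pair be strict on an open interval $J$, let $\chi\in C_c^\infty(J)$ with $\chi^2\le\frac12$, and let $\delta>0$. We claim that there is a pair, strict on $J$ and unchanged outside a compact subset of $J$, such that
\begin{equation}\label{gap}
\begin{gathered}
|\Delta'-(1-\chi^2)\Delta|\le\delta,\qquad\|\sqrt{\rho'}u'-\sqrt\rho\,u\|_2^2\le\chi^2\Delta+\delta,\\
\rho'\ge\rho-\delta,\qquad\|\rho'-\rho\|_{\bar\gamma}+\|u'-u\|_{H^1}\le\delta .
\end{gathered}
\end{equation}
Work on an interval $J'\Subset J$ containing $\supp\chi$. On it, $\Delta-[\cN]$ has a positive lower bound. Take $R$ from Lemma \ref{dec}, and add a positive multiple $c(t)\Id$ so that $\int\tr R$ is close to $\Delta$. Apply Theorem \ref{iter}(c) to $\chi^2R$ with a very small tolerance.

The functional $\int H(\rho)$ is continuous in $L^{\bar\gamma}$, so the first bound holds. With \eqref{step} it gives strictness. The difference $\sqrt{\rho'}u'-\sqrt\rho\,u$ is small in $L^1$, and hence almost orthogonal to the smooth field $\sqrt\rho\,u$. Its squared $L^2$ norm is therefore close to the increment of $\int\rho|u|^2$. This proves \eqref{gap}.

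Below we use tolerances $\delta_q\le2^{-q}$ whose total sum is as small as we wish.

\emph{The initial datum.} As in \cite{DLS10}, we first close the gap at $t=0$. Apply the basic step on intervals $(-t_q,t_q)$ with $\chi_q^2(0)=\frac12$. Here $t_q\downarrow0$ is chosen so that $\Delta_q\le2\Delta_q(0)$ on the interval. Then $\Delta_q(0)\lesssim(q+1)2^{-q}$. By \eqref{gap}, the sequence $(\rho_q,u_q,\sqrt{\rho_q}u_q)$ converges in
\[
\mathcal X=C_t(L^{\bar\gamma}\times H^1\times L^2).
\]
The limit $(\rho^\sharp,m^\sharp)$ is a strict reference pair for $t>0$. Its gap is continuous and vanishes at $t=0$. Our initial datum is $(\rho^\sharp,m^\sharp)(0)$.

\emph{The solutions.} Replace $e$ by $e_\varsigma=e-\varsigma(t-T/2)_+$. For all small $\varsigma\ge0$, the pair $(\rho^\sharp,m^\sharp)$ remains strict on an open interval $J\subset(0,\infty)$ containing $(0,T]$. Restart the iteration from this pair. Choose $t_q>0$ with $\Delta_q\le2^{-q}$ on $[0,t_q]$, and $\chi_q\in C_c^\infty(J)$ with $\chi_q^2=\frac12$ on $[t_q,T]$. Then
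\[
\sup_{[0,T]}\Delta_{q+1}\le\max\Big\{2^{-q},\ \frac12\sup_{[0,T]}\Delta_q\Big\}+2^{-q}.
\]
So $\sup_{[0,T]}\Delta_q\lesssim(q+1)2^{-q}$, and the sequence converges in $\mathcal X$ on $[0,T]$. Its value at $t=0$ is never changed.

Since $[\cN_q]<\Delta_q\to0$ on $(0,T]$, the limit is a weak solution, and $\cE=e_\varsigma$ on $[0,T]$. The smooth pairs satisfy the renormalized continuity equation, which passes to the limit in $\mathcal X$. If $\sum\delta_q$ is small, the estimates of the theorem hold, and $\mathcal D(u)\le\mathcal D(\wt m/\wt\rho)+1\le-e_\varsigma'$. This gives both forms of the energy inequality. Different values of $\varsigma$ give different energies, and hence different solutions. \qed
\medskip

\paragraph{\bf Proof of Theorem \ref{thmA}(ii)}
Note that $\alpha\ge1$. Let $(\rho,m)$ be a weak solution with Lipschitz density and the same datum. Then $m\in L^2_{t,x}$. Put
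\[
v=u-U,\qquad n=\rho v,\qquad\varrho=\rho-\bar\rho,\qquad R=\rho\,v\otimes v\ge0 .
\]
Subtracting the two systems gives
\begin{gather}
\p_t\varrho+\dv(\varrho U)=-\dv n,\qquad\p_tn+\cL v+\dv R=f,\label{diff}\\
f=-\dv(n\otimes U)-n\cdot\nabla U-\varrho\,(\p_tU+U\cdot\nabla U)-\nabla(P(\rho)-P(\bar\rho)).\notag
\end{gather}
Let $J=(0,t_0)$ with $t_0\le1$, and let $X=\int_J\int\tr R$, which is comparable to $\|v\|^2_{L^2(J\times\T^d)}$. Constants below do not depend on $t_0$.

It suffices to prove $X=0$ for some $t_0>0$. Then $\varrho=0$ on $J$ by \eqref{diff}, and by continuity in time the argument can be restarted at the last time up to which the solutions agree.

\emph{Step 1: duality.} Let $\mathcal Y$ be the space of $\varphi\in H^1(J;L^2)\cap L^2(J;H^{2\alpha})$ with $\varphi(t_0)=0$, normed by $\|\p_t\varphi\|_{L^2}+\|(-\Delta)^\alpha\varphi\|_{L^2}$. Multiplying $\cL\varphi-\rho\p_t\varphi$ by $\p_t\varphi$ shows that $\|\varphi\|_{\mathcal Y}\lesssim\|\cL\varphi-\rho\p_t\varphi\|_{L^2}$. The same holds with $1-s+s\rho$ in place of $\rho$, for $s\in[0,1]$. By the method of continuity, the operator maps $\mathcal Y$ onto $L^2$. For smooth $\varphi\in\mathcal Y$, \eqref{diff} gives $\langle v,\cL\varphi-\rho\p_t\varphi\rangle=\langle f-\dv R,\varphi\rangle$. By density,
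\[
X^{1/2}\lesssim\|f\|_{\mathcal Y'}+\|\dv R\|_{\mathcal Y'}.
\]

The first equation of \eqref{diff} gives $\|\varrho\|_{L^\infty(J;H^{-1})}\lesssim(t_0X)^{1/2}$. Both $\p_tU+U\cdot\nabla U$ and $\int_0^1P'(\bar\rho+s\varrho)\,ds$ are Lipschitz in $x$. Also $\|\varphi\|_{L^\infty_tH^1_x}+\|\varphi\|_{L^2_tH^2_x}\lesssim\|\varphi\|_{\mathcal Y}$. Hence $\|f\|_{\mathcal Y'}\lesssim(t_0X)^{1/2}$.

To estimate $\dv R$, extend $\varphi$ by zero for $t>t_0$ and evenly in $t$, and apply Lemma \ref{bil} to $\mathbf 1_JR$. We obtain
\begin{equation}\label{X}
X\lesssim(t_0+X+\|\mathsf q\|_{L^\infty})\,X,\qquad\mathsf q:=\cK*(\mathbf 1_J\dv\dv R).
\end{equation}
It remains to show that $\|\mathsf q\|_{L^\infty}\to0$ as $t_0\to0$.

\emph{Step 2: the longitudinal part.} Since $\rho$ is Lipschitz in $(t,x)$, \eqref{diff} shows that $\dv n$ is bounded. It tends to zero weakly-$*$ as $t\to0$. Moreover, $\dv v=\rho^{-1}(\dv n-v\cdot\nabla\rho)$. Taking the divergence of the second equation in \eqref{diff}, we get
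\[
\mathbf 1_J\dv\dv R=-\p_t(\mathbf 1_J\dv n)-\delta_{t_0}\dv n(t_0)+\sum_iD_i(\mathbf 1_Jh_i).
\]
The sum is finite, $|h_i|\lesssim1+|v|$, and each $D_i$ is $(-\Delta)^\alpha$ or a spatial derivative of order at most two.

Since $\|\p_t\cK(t)\|_1\le1$, the first term contributes $O(t_0)$ to $\mathsf q$. The second contributes at most $\int_0^1\|G_{\theta^{1/\alpha}}*\dv n(t_0)\|_\infty\,d\theta$, which tends to zero by dominated convergence.

For the last terms let $r=\theta^{1/(2\alpha)}$, and put
\[
\mathcal M(r)=\sup\int_{J'}\int_{B_r(x_0)}(1+|v|^2)\,dx\,dt,
\]
where the supremum is over $x_0$ and over intervals $J'\subset J$ with $|J'|\le2\theta$. On $\R^d$ we have $|D_iG_{r^2}(z)|\lesssim r^{-d-2\alpha}(1+|z|/r)^{-d-1}$. Cover $\R^d$ by balls of radius $r$ and use the Cauchy--Schwarz inequality. The contribution of these terms to $\mathsf q$ is then at most
\begin{equation}\label{last}
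C\int_0^1\theta^{-\frac12-\frac d{4\alpha}}\,\mathcal M(\theta^{1/(2\alpha)})^{\frac12}\,d\theta .
\end{equation}
Since $\mathcal M\lesssim t_0+X\to0$, this tends to zero if $\alpha>d/2$.

\emph{Step 3: the endpoint $\alpha=d/2$.} For $r\le\frac18$ let $\psi=\chi_0(4|x-x_0|)\,(r^2+|x-x_0|^2)^{1/2}$. Then $\psi$ is bounded, and
\[
\nabla^2\psi\ge(cr^{-1}\mathbf 1_{B_r(x_0)}-C)\,\Id,\qquad\|\nabla\psi\|_{H^d}\lesssim r^{-d/2}.
\]
Test the second equation of \eqref{diff} with $\nabla\psi$ over $J'$, where $|J'|\le2r^d$. The boundary terms $\int n\cdot\nabla\psi=-\int\psi\dv n$ are bounded. Since $v\in L^2_{t,x}$ and $f\in L^2_tH^{-1}_x$, the terms with $\cL v$ and $f$ are $\lesssim|J'|^{1/2}\|\nabla\psi\|_{H^d}\lesssim1$. Hence $\int_{J'}\int R:\nabla^2\psi\lesssim1$. As $R\ge0$, this gives $\mathcal M(r)\lesssim r$.

By dominated convergence, \eqref{last} tends to zero in this case as well. So \eqref{X} forces $X=0$ for small $t_0$, and the proof is complete. \qed

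\end{document}
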